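\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{conjecture}[theorem]{Conjecture}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fQ}{\mathfrak{Q}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\rep}{\overline{\rho}}
\newcommand{\N}{\mathrm{N}}

\title{\bf Degree-independent bounds for rational cycles of polynomials of even degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

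\begin{document}
\maketitle

\begin{abstract}
Let $K$ be a totally real field. We prove that the number of $K$-rational
periodic points of $z^d+c$, for $c\in K$ and $d\geq 5$, is bounded in terms
of $K$ and the set of primes dividing $d$. The bound depends neither on $c$
nor on the size of $d$, and no form of the $abc$-conjecture is assumed. We
obtain a similar bound for the cycle lengths, other than powers of $2$, of
polynomials of even degree with $S$-integral non-constant coefficients and
arbitrary constant term. The proof attaches Frey elliptic curves to periodic
points and lowers the level modulo a prime divisor of $d-1$.

When $K=\Q$ we deduce new cases of a conjecture of Hutz. For example,
$z^d+c$ has no rational cycle of length greater than $2$ for all but finitely
many degrees $d=2^i3^j11^k13^l$ with $i\geq 2$.
\end{abstract}

\section{Introduction}

By a theorem of Northcott, a polynomial $f$ of degree $d\geq 2$ over a number
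field $K$ has finitely many preperiodic points in $K$. In analogy with the
theorems of Mazur and Merel on torsion points, Morton and Silverman
\cite{MS94} predicted that their number is bounded uniformly. For polynomials
their conjecture reads as follows.

\begin{conjecture}[Morton--Silverman]\label{MSconj}
The number of $K$-rational preperiodic points of $f$ is bounded in terms of
$d$ and $[K:\Q]$.
\end{conjecture}

A point $x$ is \textit{periodic} if $f^n(x)=x$ for some $n\geq 1$, where $f^n$
is the $n$-th iterate. Its orbit is then a \textit{cycle}, and the least such
$n$ is the \textit{length} of the cycle.

The family that has received the most attention is $z^d+c$. Here one expects
more than Conjecture~\ref{MSconj}, namely a bound that does not grow with $d$.
If $d$ is odd and $K$ has a real place this is elementary, because $z^d+c$ is
an increasing function on $\mathbb{R}$. For even $d$ the real place gives no
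such restriction. On the basis of extensive computations, Hutz \cite{Hutz}
made a conjecture that includes the following statement.

\begin{conjecture}[Hutz]\label{Hconj}
If $d>2$ is even and $c\in\Q$, then every rational cycle of $z^d+c$ has length
at most $2$.
\end{conjecture}

Some results in this direction are collected in Table~\ref{tab}. The bounds in
the table that are uniform in $c$ and apply to even $d$ rely on the
$abc$-conjecture. Fermat-type equations appear in the work of Panraksa
\cite{Pan}, who uses them to exclude non-trivial rational $2$-cycles for
certain degrees.

\begin{table}[ht]
\centering
\begin{tabular}{|l|l|l|l|}
\hline
Polynomials & Bound depends on & Assumes & Reference\\ \hline
all, of degree $d$ & $K$, $d$, number of bad primes & & Benedetto \cite{Ben}\\ \hline
$z^d+c$ over $\Q$, $d$ odd & nothing & & Narkiewicz \cite{Nar13}\\ \hline
$z^d+c$, $d\geq 5$ & $K$, $d$ & $abc$ & Looper \cite{Loo}\\ \hline
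$z^d+c$ over $\Q$, $d$ large & nothing & $abc$ & Panraksa \cite{Pan}\\ \hline
$z^d+c$, $d$ large & $K$ & $abc$ & Doyle--Hindes \cite{DH}\\ \hline
\end{tabular}
\caption{Some bounds for rational periodic points and cycle lengths}
\label{tab}
\end{table}

In this paper we replace the $abc$-conjecture by the modular method, in the
form developed over totally real fields by Freitas and Siksek \cite{FS}. The
argument has three steps.

\begin{itemize}
\item[\textbf{Step 1.}] \textbf{From periodic points to Frey curves.} At a
prime of good reduction, suitable ratios of differences of periodic points are
units. These are the dynamical units of Narkiewicz \cite{Nar89} and
Morton--Silverman \cite{MS95}. At a prime in the denominator of $c$ the
polynomial is expanding, a fact also exploited in \cite{Ben,Loo,DH}, and the
same ratios have valuation divisible by $d-1$. This gives a Fermat equation of
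exponent $d-1$, and hence a Frey curve.
\item[\textbf{Step 2.}] \textbf{Level lowering.} Modulo a prime $p\mid d-1$,
the primes in the denominator of $c$ disappear from the level, apart from
those in a fixed finite set. Comparing traces of Frobenius shows that a given
prime $\fq$ outside this set cannot be in the denominator once $p$ is large.
If $d-1$ has no large prime factor we use Faltings' theorem instead.
\item[\textbf{Step 3.}] \textbf{Good reduction.} A single prime of good
reduction bounds the length of a cycle, independently of the degree.
\end{itemize}

The passage in Step 1 has a classical counterpart in the work of Hellegouarch
and Demjanenko, which relates torsion points of elliptic curves to Fermat's
equation.

\subsection{Our Results}

Let $S$ be a finite set of primes of $K$. We call
\begin{equation}\label{f}
f(z)=a_dz^d+\dots+a_1z+c\in K[z]
\end{equation}
\textit{$S$-admissible} if $a_1,\dots,a_d\in\cO_S$ and $da_d\in\cO_S^*$. No
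condition is placed on $c$, so $f$ may have bad reduction at arbitrarily many
primes. In particular $z^d+c$ is $S$-admissible whenever $S$ contains the
primes dividing $d$. All our bounds come from the following integrality
theorem.

\begin{theorem}\label{main}
Let $K$ be a totally real field, $S$ a finite set of primes of $K$ and
$\fq\notin S$ a prime. There is a constant $d_0$, depending only on $K$, $S$
and $\fq$, with the following property. Let $f$ as in \eqref{f} be
$S$-admissible of even degree $d>d_0$, and suppose that one of the following
holds:
\begin{enumerate}
\item $\gcd(d,\N\fq-1)=2$, and $f$ has a $K$-rational cycle whose length is
not a power of $2$;
\item $f\in K[z^e]$ for some $e\geq 4$ divisible by $\gcd(d,\N\fq-1)$, and $f$
has at least two periodic points in $K$.
\end{enumerate}
Then $v_\fq(c)\geq 0$.
\end{theorem}

\begin{theorem}\label{main2}
Let $K$ be a totally real field and $S$ a finite set of primes of $K$. There
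is a constant $B_{K,S}$ with the following property. Let $f$ be
$S$-admissible of even degree $d\geq 6$, and let $n$ be the length of a
$K$-rational cycle of $f$.
\begin{enumerate}
\item Either $n\leq B_{K,S}$, or $n$ is a power of $2$.
\item If $f\in K[z^e]$ for some even $e\geq 4$, then $n\leq B_{K,S}$.
\end{enumerate}
\end{theorem}

The constant is independent of the degree and of all the coefficients of $f$.
For unicritical polynomials we can bound the total number of periodic points.

\begin{corollary}\label{uni}
Let $K$ be a totally real field and $N$ a positive integer. There is a
constant $B_{K,N}$ such that $z^d+c$ has at most $B_{K,N}$ periodic points in
$K$, for every $c\in K$ and every $d\geq 5$ that divides a power of $N$.
\end{corollary}

Over $\Q$ the bounds on cycle lengths can often be made explicit.

\begin{corollary}\label{hutz}
Let $N$ be a positive integer. Conjecture~\ref{Hconj} holds for all but
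finitely many of the degrees $d$ that divide a power of $N$ and satisfy
$4\mid d$, $5\nmid d$ and $21\nmid d$.
\end{corollary}

\begin{corollary}\label{two}
Let $P\in\Z[1/2][z]$ be monic of degree $2^k\geq 4$, and let $c\in\Q$. Then
the length of a rational cycle of $P(z)+c$ is $3$, $6$, $9$ or a power of $2$.
\end{corollary}

\begin{remark}
These results fall short of Conjectures~\ref{MSconj} and~\ref{Hconj} in the
following ways.
\begin{itemize}
\item The constants depend on the field $K$ and on the primes dividing $d$.
They are ineffective, since Faltings' theorem is used.
\item For polynomials without the symmetry in Theorem~\ref{main2}(ii), we do
not bound cycles whose length is a power of $2$.
\item We do not bound the points that are preperiodic but not periodic.
\end{itemize}
\end{remark}

\subsection{Notational conventions}

For a prime $\fp$ of a number field, $v_\fp$ is the normalized valuation and
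$\N\fp$ is the size of the residue field. We write $\cO_S$ for the ring of
$S$-integers. If $L/K$ is a finite extension, the set of primes of $L$ above
$S$ is again denoted by $S$. An $S$-admissible polynomial remains
$S$-admissible over $L$. The group of $e$-th roots of unity is $\mu_e$, and
$1$ counts as a power of $2$.

Throughout, $f$ is $S$-admissible of even degree $d\geq 4$, and
\[
m:=d-1.
\]
Both $d$ and $a_d$ are $S$-units, so we may and do assume that $S$ contains
the primes above $2$.

For an elliptic curve $E$ over a number field $F$, we denote by $\rep_{E,p}$
the representation of $\mathrm{Gal}(\overline F/F)$ on $E[p]$, by $\cN_E$ the
conductor, and by $\Delta_\fp$ a minimal discriminant at $\fp$. The ideal
$\cN_p$ is obtained from $\cN_E$ by removing the primes $\fp$ of
multiplicative reduction with $p\mid v_\fp(\Delta_\fp)$.

\section{Constructing Frey Elliptic Curves}\label{construct}

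\subsection{Valuations of Periodic Points}

In this subsection $L/K$ is a finite extension, $\fp\notin S$ is a prime of
$L$, and $v=v_\fp$. Periodic points are taken in $L$. Note that $f$ is
injective on the set of its periodic points.

\begin{lemma}\label{good}
Suppose that $v(c)\geq 0$. Then periodic points are integral at $\fp$, and any
two distinct periodic points $x,y$ satisfy $v(f(x)-f(y))=v(x-y)$.
\end{lemma}

\begin{proof}
If $v(x)<0$ then $v(f(x))=dv(x)<v(x)$, so $x$ is not periodic. For integral
$x$ and $y$ the difference $x-y$ divides $f(x)-f(y)$. Hence the sequence
$v(f^k(x)-f^k(y))$ is non-decreasing. It is also periodic, so it is constant.
\end{proof}

\begin{lemma}\label{bad}
Suppose that $v(c)<0$ and that $f$ has a periodic point. Put $t:=v(c)/d$.
\begin{enumerate}
\item Every periodic point has valuation $t$, so $t\in\Z$. Any two periodic
points $x,y$ satisfy $(x/y)^d\equiv 1\pmod\fp$.
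\item If $x,y\in L$ are distinct, $v(x)=v(y)=t$ and $v(x-y)>t$, then
\[
v(f(x)-f(y))=v(x-y)+mt.
\]
\item If $x,y$ are distinct periodic points, there is a $k\geq 0$ with
\[
v(f^k(x)-f^k(y))=t\qquad\text{and}\qquad v(x-y)=t-kmt.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) If $v(x)<t$ then $v(f(x))=dv(x)<v(x)$, so the valuations along the orbit
decrease strictly. If $v(x)>t$ then $v(f(x))=v(c)<t$, and we are back in the
first case. So a periodic point $x$ has $v(x)=v(f(x))=t$. It follows that
\[
v(a_dx^d+c)=v\Big(f(x)-\sum_{i=1}^{d-1}a_ix^i\Big)\geq mt>v(c).
\]
Thus $a_dx^d/c\equiv-1\pmod\fp$. The same holds for $y$, and we divide.

(ii) We have
\[
\frac{f(x)-f(y)}{x-y}=\sum_{i=1}^{d}a_i\,(x^{i-1}+x^{i-2}y+\dots+y^{i-1}).
\]
Since $y/x\equiv 1\pmod\fp$ and $t<0$, the right-hand side divided by $x^m$ is
congruent to $da_d$ modulo $\fp$. This is a unit.

(iii) By (i), the integers $v(f^k(x)-f^k(y))$ are at least $t$. By (ii), each
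of them that exceeds $t$ is followed by one that is smaller by $m|t|$. So they
reach $t$, and we take the first $k$ for which this happens.
\end{proof}

\subsection{Diophantine Equations Related to Periodic Points}

An \textit{$m$-triple} over $L$ is a triple $(A,B,C)$ of non-zero elements of
$L$ such that $A+B+C=0$ and
\[
v_\fp(A)\equiv v_\fp(B)\equiv v_\fp(C)\pmod m\qquad\text{for all }\fp\notin S.
\]
We say that it is \textit{degenerate} at $\fp$ if these three valuations are
not all equal. Both notions are unchanged by scaling, and both are preserved
when $L$ is enlarged. An $m$-triple is an $m_0$-triple for each $m_0\mid m$.

\begin{proposition}\label{tripleI}
Let $(x_i)_{i\in\Z/n\Z}$ be a $K$-rational cycle of length $n$, with
$f(x_i)=x_{i+1}$. Let $\ell$ be an odd prime dividing $n$, and put
$a:=n/\ell$. Then for every $i$,
\begin{equation}\label{I}
(x_i-x_{i+a},\quad x_{i+a}-x_{i+2a},\quad x_{i+2a}-x_i)
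\end{equation}
is an $m$-triple over $K$.
\end{proposition}

\begin{proof}
The three points are distinct because $\ell\geq 3$. Let $\fp\notin S$. If
$v_\fp(c)<0$, all three valuations are congruent to $t$ modulo $m$ by
Lemma~\ref{bad}(iii).

Suppose that $v_\fp(c)\geq 0$. By Lemma~\ref{good}, the quantity
$\delta(b):=v_\fp(x_j-x_{j+b})$ does not depend on $j$. A telescoping sum
gives $\delta(kb)\geq\delta(b)$ for all $k\geq 1$. As $\ell$ is odd, each of
$a$ and $2a$ is a multiple of the other in $\Z/n\Z$. Hence
$\delta(a)=\delta(2a)$, and the three valuations are equal.
\end{proof}

\begin{proposition}\label{tripleII}
Suppose that $f\in K[z^e]$ with $e$ even, and let
$\zeta\in\mu_e\setminus\{\pm1\}$. Let $x,y\in K$ be distinct periodic points.
Then
\begin{equation}\label{II}
(x-\zeta y,\quad y-\zeta x,\quad(\zeta-1)(x+y))
\end{equation}
is an $m$-triple over $K(\zeta)$.
\end{proposition}

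\begin{proof}
The entries add up to zero. Since $e\mid d$, the element $\zeta-1$ is an
$S$-unit. So up to $S$-units the entries are $x-\xi y$ with
$\xi\in\{\zeta,\zeta^{-1},-1\}$. They are non-zero, because
$f(\xi y)=f(y)\neq f(x)$. Let $\fp\notin S$ be a prime of $K(\zeta)$.

If $v_\fp(c)\geq 0$, then $(x-y)(x-\xi y)$ divides $x^e-y^e$, which divides
$f(x)-f(y)$, in the local ring at $\fp$. Lemma~\ref{good} now gives
$v_\fp(x-\xi y)=0$.

If $v_\fp(c)<0$, then either $v_\fp(x-\xi y)=t$, or Lemma~\ref{bad}(ii)
applies to $x$ and $\xi y$ and gives
\[
v_\fp(x-\xi y)=v_\fp(f(x)-f(y))-mt.
\]
By Lemma~\ref{bad}(iii), we have $v_\fp(x-\xi y)\equiv t\pmod m$ in both
cases.
\end{proof}

For a fixed exponent there are only finitely many triples. This is the
simplest case of the argument of Darmon and Granville \cite{DG}.

\begin{lemma}\label{finite}
Let $L/K$ be a finite extension and $m_0\geq 4$. Up to scaling, there are
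finitely many $m_0$-triples over $L$.
\end{lemma}

\begin{proof}
The classes of $A/C$ and $B/C$ lie in the subgroup of $L^*/(L^*)^{m_0}$ on
which $v_\fp$ vanishes modulo $m_0$ for all $\fp\notin S$. This subgroup is
finite. So, up to scaling,
$(A,B,C)=(\alpha X^{m_0},\beta Y^{m_0},Z^{m_0})$ with $\alpha,\beta$ in a
finite set and $X,Y,Z\in L$. Each curve
$\alpha X^{m_0}+\beta Y^{m_0}+Z^{m_0}=0$ has genus at least $3$, so it has
finitely many $L$-points by Faltings' theorem \cite{Fal}.
\end{proof}

\subsection{Frey Elliptic Curves}\label{frey}

Fix a prime $\fq\notin S$ of $K$. Let $M_0$ be four times the product of the
odd rational primes below $S$, and put $M:=M_0(\N\fq-1)$. Let $L$ be the field
obtained by adjoining $\mu_M$ to the Galois closure of the totally real field
$K$. Then $L$ is a CM field, and its maximal totally real subfield $F$ is
Galois over $\Q$ and contains $K$. Choose a finite set $T\supseteq S$ of
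primes of $K$ such that $\fq\notin T$ and the ring $\cO_T\subset K$ is
principal. All these data depend only on $K$, $S$ and $\fq$.

Given a triple $(A,B,C)$ of the form \eqref{I}, scale it so that its entries
are coprime in $\cO_T$, and define
\begin{equation}\label{EI}
E:\ Y^2=X(X-A)(X+B).
\end{equation}

Given a triple of the form \eqref{II} with $\zeta\in\mu_M$, scale the pair
$(x,y)$ so that $x$ and $y$ are coprime in $\cO_T$. Put
$\omega:=\zeta+\zeta^{-1}\in F$ and $h:=x^2-\omega xy+y^2$, and define
\begin{equation}\label{EII}
E:\ Y^2=X\big(X^2+(2+\omega)(x-y)X+(2+\omega)h\big).
\end{equation}
Although the triple involves $\zeta$, this curve is defined over $F$. When
$\zeta$ has order $6$ it is Kraus' curve for signature $(3,3,p)$ \cite{Kra}.
Frey curves built from the real quadratic factors of $x^r+y^r$ are due to
Freitas \cite{Fre}, and they were used over totally real base fields by Mocanu
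\cite{Moc}.

\subsection{Arithmetic Invariants}

\begin{proposition}\label{invariants}
Let $E/F$ be one of the curves \eqref{EI}, \eqref{EII}, and let $\fp\notin T$
be a prime of $F$. Then $E$ is semistable at $\fp$ and
$m\mid v_\fp(\Delta_\fp)$. If the corresponding triple is degenerate at a
prime of $L$ above $\fp$, then $E$ has multiplicative reduction at $\fp$.
\end{proposition}

\begin{proof}
Let $w$ be the valuation at a prime of $L$ above $\fp$. After our scaling, the
entries $A,B,C$ of the triple are $w$-integral and not all of them have
positive valuation. For \eqref{II} this holds because $x$ and $y$ are linear
combinations of $A$ and $B$ with denominator $1-\zeta^2$, which is an
$S$-unit. As $A+B+C=0$, two of the entries are $w$-units. The third has
valuation divisible by $m$, and this valuation is positive exactly when the
triple is degenerate.

For \eqref{EI} we have
\[
\Delta=16(ABC)^2,\qquad c_4=16(C^2-AB).
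\]
For \eqref{EII} we use the identities $AB=-\zeta h$ and
$(2+\omega)(x-y)^2+(2-\omega)(x+y)^2=4h$, which give
\[
\Delta=16(2+\omega)^2(\omega^2-4)\,h^2(x+y)^2,\qquad
c_4=16\big((\omega^2-4)(x+y)^2+(2+\omega)h\big).
\]
The elements $2$, $2+\omega=\zeta^{-1}(1+\zeta)^2$ and
$\omega^2-4=(\zeta-\zeta^{-1})^2$ are $S$-units. So in both cases
$w(\Delta)=2w(ABC)$, and $w(c_4)=0$ whenever $w(\Delta)>0$. Hence the model is
minimal and semistable at $\fp$, and the reduction is multiplicative if the
triple is degenerate. Finally $m\mid v_\fp(\Delta)$, because $m\mid w(\Delta)$,
$m$ is odd and $[L:F]=2$.
\end{proof}

\section{Theoretical Background}

\subsection{Modularity}

The following theorem is due to Freitas, Le Hung and Siksek \cite{FLS}.

\begin{theorem}\label{modular}
Let $F$ be a totally real field. There is a finite subset $J_F\subset F$ such
that every elliptic curve over $F$ with $j$-invariant outside $J_F$ is
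modular.
\end{theorem}

\subsection{Irreducibility}

We use the criterion of Freitas and Siksek \cite[Theorem 2]{FSirr}, which
rests on Merel's uniform boundedness theorem.

\begin{theorem}\label{irred}
Let $F$ be a totally real field that is Galois over $\Q$. There is a constant
$C_F$ such that $\rep_{E,p}$ is irreducible for every prime $p>C_F$ and every
elliptic curve $E/F$ that is semistable at the primes above $p$.
\end{theorem}

\subsection{Level Lowering}

The results of Fujiwara, Jarvis and Rajaei combine to give the following
statement, see \cite[Theorem 7]{FS}.

\begin{theorem}\label{ll}
Let $F$ be a totally real field and $p\geq 5$ a prime unramified in $F$. Let
$E/F$ be a modular elliptic curve with $\rep_{E,p}$ irreducible. Suppose that
for every $\fp\mid p$ the curve $E$ is semistable at $\fp$ and
$p\mid v_\fp(\Delta_\fp)$. Then $\rep_{E,p}\sim\rep_{\ff,\varpi}$ for some
Hilbert newform $\ff$ of parallel weight $2$ and level $\cN_p$, and some prime
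$\varpi\mid p$ of its field of eigenvalues.
\end{theorem}

\subsection{Cycles at a Prime of Good Reduction}

Part (i) below is \cite[Theorem 1.1]{MS94}, and parts (ii) and (iii) are due
to Pezda \cite{Pez}. See also \cite[\S 2.6]{Sil}.

\begin{theorem}\label{local}
Let $R$ be the ring of integers of a finite extension of $\Q_q$, with residue
field $k$. Let $g\in R[z]$ have degree at least $2$ and unit leading
coefficient, and consider a cycle of $g$ in $R$ of length $n$.
\begin{enumerate}
\item Let $n_0$ be the length of the reduced cycle, and let $\mu\in k$ be the
product of the values of $g'$ along the reduced cycle. If $\mu=0$ then
$n=n_0$. Otherwise $n$ divides $n_0(\#k-1)q^s$ for some $s\geq 0$.
\item The length $n$ is bounded by a constant depending only on $R$.
\item If $R=\Z_3$ then $n\in\{1,2,3,4,6,9\}$.
\end{enumerate}
\end{theorem}

\section{Proof of Theorem \ref{main}}

We first record the output of the modular method. Its proof ends with the
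usual comparison of traces at a prime removed from the level, as in \cite{KO}.

\begin{proposition}\label{nomult}
Let $F$ be a totally real field that is Galois over $\Q$, let $T$ be a finite
set of primes of $F$, and let $\fQ\notin T$ be a prime. There is a constant
$p_0$ such that for each prime $p>p_0$, no elliptic curve $E/F$ has both of
the following properties:
\begin{enumerate}
\item for all $\fp\notin T$, the curve $E$ is semistable at $\fp$ and
$p\mid v_\fp(\Delta_\fp)$;
\item $E$ has multiplicative reduction at $\fQ$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $E$ be such a curve. We enlarge $p_0$ several times, each time in terms of
$F$, $T$ and $\fQ$ only. To begin with, we may assume that $p\geq 5$, that $p$
is unramified in $F$, and that no prime of $T\cup\{\fQ\}$ lies above $p$.

We have $v_\fQ(j_E)=-v_\fQ(\Delta_\fQ)\leq-p$. So $j_E\notin J_F$ for large
$p$, and $E$ is modular by Theorem~\ref{modular}. For $p>C_F$ the
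representation $\rep_{E,p}$ is irreducible by Theorem~\ref{irred}.
Theorem~\ref{ll} then gives $\rep_{E,p}\sim\rep_{\ff,\varpi}$ with $\ff$ of
level $\cN_p$. By (i), only primes of $T$ divide $\cN_p$. Moreover, the
exponent of $\fp$ in the conductor of an elliptic curve is at most
$2+3v_\fp(3)+6v_\fp(2)$. Thus $\ff$ belongs to a finite set that depends only
on $F$ and $T$.

By the theory of the Tate curve, $\rep_{E,p}(\mathrm{Frob}_\fQ)$ has trace
$\pm(\N\fQ+1)$. As $\fQ\nmid p\,\cN_p$, we get
\[
a_\fQ(\ff)^2\equiv(\N\fQ+1)^2\pmod\varpi.
\]
The two sides are different algebraic integers, because a cuspidal eigenform
satisfies $|a_\fQ(\ff)|<\N\fQ+1$. So $p$ divides one of finitely many non-zero
integers, and we take $p_0$ larger than their absolute values.
\end{proof}

Next we show that a pole of $c$ produces a degenerate triple.

\begin{lemma}\label{degenerate}
Let $\fq\notin S$, and suppose that $f$ satisfies condition (i) or (ii) of
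Theorem~\ref{main}. If $v_\fq(c)<0$, there is a triple of the form \eqref{I}
or \eqref{II}, respectively, which is degenerate at a prime above $\fq$. In
the second case we may take $\zeta\in\mu_M$, and even $\zeta\in\mu_{M_0}$ if
$\gcd(d,\N\fq-1)=2$.
\end{lemma}

\begin{proof}
Put $r:=\gcd(d,\N\fq-1)$ and $t:=v_\fq(c)/d$. Note that $r$ is even. By
Lemma~\ref{bad}(i), the ratio of any two $K$-rational periodic points reduces
to an $r$-th root of unity modulo $\fq$.

In case (i), we use the notation of Proposition~\ref{tripleI}. By
Lemma~\ref{bad}(iii) there is an $i$ with $v_\fq(x_i-x_{i+a})=t$. As $r=2$,
this means that $x_{i+a}/x_i\equiv-1\pmod\fq$. Also
$x_{i+2a}/x_i\equiv\pm1\pmod\fq$. So one of the last two entries of \eqref{I}
has valuation greater than $t$, and the triple is degenerate at $\fq$.

In case (ii), $e$ is even because $r\mid e$. By Lemma~\ref{bad}(iii) there are
periodic points $x,y\in K$ with $v_\fq(x-y)=t$. Modulo a prime above $\fq$ we
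then have $x/y\equiv\xi$ for some $\xi\in\mu_r\setminus\{1\}$. If
$\xi\neq-1$, take $\zeta=\xi$. If $\xi=-1$, take $\zeta\in\mu_e$ of order $4$
or of odd prime order. Such a $\zeta$ exists because $e\geq 4$, and it lies in
$\mu_{M_0}$ because $e\mid d$. The roots of unity $\zeta$, $\zeta^{-1}$ and
$-1$ are distinct modulo our prime, and $x/y$ is congruent to one of them.
Hence exactly one entry of \eqref{II} has larger valuation than $x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $L$, $F$ and $T$ be as in Section~\ref{frey}. Let $p_0$ be the largest of
the constants in Proposition~\ref{nomult}, as $\fQ$ runs over the primes of
$F$ above $\fq$. Suppose that $d\geq 6$ and $v_\fq(c)<0$. We must bound $d$.

By Lemma~\ref{degenerate} and Propositions~\ref{tripleI} and~\ref{tripleII},
there is an $m$-triple $(A,B,C)$ over $L$, of the form \eqref{I} or
\eqref{II}, which is degenerate at a prime above $\fq$. Let $w$ be the
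valuation of $L$ at this prime, and let $E/F$ be the Frey curve of the triple.
By Proposition~\ref{invariants}, for every prime $p\mid m$ the curve $E$ has
both properties in Proposition~\ref{nomult}, for some $\fQ\mid\fq$. Therefore
all prime factors of $m$ are at most $p_0$.

Since $m$ is odd and $m\geq 5$, it has a divisor $m_0$ that is either $9$ or a
prime between $5$ and $p_0$. Now $(A,B,C)$ is an $m_0$-triple, so by
Lemma~\ref{finite} the pair $(A/C,B/C)$ lies in a finite set depending only on
$K$, $S$ and $\fq$. On the other hand, one of $w(A/C)$ and $w(B/C)$ is a
non-zero multiple of $m$. This bounds $m$, and hence $d$.
\end{proof}

\section{Proof of Theorem \ref{main2}}

Since $K$ has a real place, $\mathrm{Gal}(K(\mu_{M_0})/K)$ contains an element
acting on $\mu_{M_0}$ by inversion. By Chebotarev's theorem, the set $\Sigma$
of primes $\fq\notin S$ of $K$ with $\N\fq\equiv-1\pmod{M_0}$ is infinite.
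Every prime factor of $d$ divides $M_0$, and $4\mid M_0$. Hence
\begin{equation}\label{gcd}
\gcd(d,\N\fq-1)=2\qquad\text{for all }\fq\in\Sigma.
\end{equation}

Fix $\fq_1\in\Sigma$, and let $d_0$ be the constant of Theorem~\ref{main} for
$\fq_1$. By Lemma~\ref{finite} there are, up to scaling, finitely many
$m_0$-triples over $K(\mu_{M_0})$ with $5\leq m_0<d_0$. So we can fix
$\fq_2\in\Sigma$ such that none of them is degenerate at a prime above
$\fq_2$. Both $\fq_1$ and $\fq_2$ depend only on $K$ and $S$.

Now let $f$ and $n$ be as in the theorem. Assume that $n$ is not a power of
$2$, or that $n\geq 2$ and $f\in K[z^e]$ for some even $e\geq 4$. By
\eqref{gcd}, condition (i) or (ii) of Theorem~\ref{main} holds for every prime
in $\Sigma$. If $d>d_0$, that theorem gives $v_{\fq_1}(c)\geq 0$. If
$6\leq d\leq d_0$, then Lemma~\ref{degenerate} and the choice of $\fq_2$ give
$v_{\fq_2}(c)\geq 0$.

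So for $i=1$ or $i=2$, the polynomial $f$ is integral at $\fq_i$ with unit
leading coefficient, and the cycle is integral at $\fq_i$ by Lemma~\ref{good}.
Theorem~\ref{local}(ii) bounds $n$ in terms of the completions of $K$ at
$\fq_1$ and $\fq_2$. This proves both parts. \qed

\section{Proof of Corollaries \ref{uni}, \ref{hutz} and \ref{two}}

To pass from the lengths of cycles to the number of periodic points, we use a
real embedding.

\begin{lemma}\label{real}
Let $g(z)=z^d+c$ with $d\geq 2$ and $c\in\mathbb{R}$. Then $g^n(x)=x$ has at
most $2^{n+1}+1$ real solutions.
\end{lemma}

\begin{proof}
Every real number has at most two real preimages under $g$. So $g^n$ has at
most $1+2+\dots+2^{n-1}$ real critical points, and their complement consists
of at most $2^n$ intervals. The Schwarzian derivative of $g$ is
$(1-d^2)/(2z^2)<0$. By the chain rule, $g^n$ has negative Schwarzian
derivative on each of these intervals, and therefore $|(g^n)'|^{-1/2}$ is
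strictly convex there. Hence $(g^n)'$ takes the value $1$ at most twice on
each interval. Rolle's theorem completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{uni}]
Embed $K$ in $\mathbb{R}$. If $d$ is odd, then $z^d+c$ is increasing, so all
its real cycles have length $1$. If $d$ is even, let $S$ be the set of primes
dividing $2N$. Theorem~\ref{main2}(ii) with $e=d$ shows that all $K$-rational
cycles have length at most $B_{K,S}$. In both cases Lemma~\ref{real} bounds
the number of periodic points.
\end{proof}

\begin{proof}[Proof of Corollary \ref{hutz}]
There are finitely many possibilities for the set $S$ of primes dividing $d$,
so we may fix it. Put $q_1:=5$. Put $q_2:=3$ if $3\nmid d$, and $q_2:=7$
otherwise. The hypotheses give $q\nmid d$ and $(q-1)\mid d$ for
$q\in\{q_1,q_2\}$.

Suppose that $f=z^d+c$ has a rational cycle of length $n\geq 3$, and let
$q\in\{q_1,q_2\}$. If $d$ is large in terms of $S$, then $c$ is $q$-integral
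by Theorem~\ref{main}(ii) with $e=d$. Modulo $q$, the map $f$ sends $0$ to $c$
and every other residue to $1+c$. So the reduced cycle has length at most $2$.
If it contained $0$, then Theorem~\ref{local}(i) would give $n\leq 2$.
Therefore the reduced cycle is the fixed point $1+c$, and $n$ divides
$(q-1)q^s$ for some $s$.

Thus $n$ divides both $4\cdot 5^s$ and $6\cdot 21^s$ for some $s$. This forces
$n\mid 2$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{two}]
The polynomial $f=P+c$ is $S$-admissible for $S=\{2\}$. Let $p$ be a prime
divisor of $m=2^k-1$. After scaling and reordering, an $m$-triple over $\Q$
has the form $(X^p,2^\alpha Y^p,Z^p)$, where $X,Y,Z$ are non-zero integers,
$0\leq\alpha<p$, and the entries are coprime. The equation
\[
X^p+2^\alpha Y^p+Z^p=0
\]
has no such solution except $\alpha=1$ and $(X,Y,Z)=\pm(1,-1,1)$. This is due
to Euler and Legendre for $p=3$, and to Wiles \cite{Wil}, Ribet \cite{Rib} and
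Darmon--Merel \cite{DM} for $p\geq 5$. In particular, no $m$-triple over $\Q$
is degenerate at $3$.

Suppose that $f$ has a rational cycle whose length $n$ is not a power of $2$.
Since $\gcd(2^k,3-1)=2$, Lemma~\ref{degenerate} shows that the constant term
of $f$ is $3$-integral. Then $n\in\{3,6,9\}$ by Lemma~\ref{good} and
Theorem~\ref{local}(iii).
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ben} R.~Benedetto, \textit{Preperiodic points of polynomials over
global fields}, J. reine angew. Math. 608 (2007), 123--153.

\bibitem{DG} H.~Darmon and A.~Granville, \textit{On the equations $z^m=F(x,y)$
and $Ax^p+By^q=Cz^r$}, Bull. London Math. Soc. 27 (1995), 513--543.

\bibitem{DM} H.~Darmon and L.~Merel, \textit{Winding quotients and some
variants of Fermat's Last Theorem}, J. reine angew. Math. 490 (1997), 81--100.

\bibitem{DH} J.~R.~Doyle and W.~Hindes, \textit{Unicritical polynomials over
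$abc$-fields: from uniform boundedness to dynamical Galois groups}, preprint
(2024).

\bibitem{Fal} G.~Faltings, \textit{Endlichkeitss\"atze f\"ur abelsche
Variet\"aten \"uber Zahlk\"orpern}, Invent. Math. 73 (1983), 349--366.

\bibitem{Fre} N.~Freitas, \textit{Recipes to Fermat-type equations of the form
$x^r+y^r=Cz^p$}, Math. Z. 279 (2015), 605--639.

\bibitem{FLS} N.~Freitas, B.~V.~Le Hung and S.~Siksek, \textit{Elliptic curves
over real quadratic fields are modular}, Invent. Math. 201 (2015), 159--206.

\bibitem{FS} N.~Freitas and S.~Siksek, \textit{The asymptotic Fermat's Last
Theorem for five-sixths of real quadratic fields}, Compos. Math. 151 (2015),
1395--1415.

\bibitem{FSirr} N.~Freitas and S.~Siksek, \textit{Criteria for irreducibility
of mod $p$ representations of Frey curves}, J. Th\'eor. Nombres Bordeaux 27
(2015), 67--76.

\bibitem{Hutz} B.~Hutz, \textit{Determination of all rational preperiodic
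points for morphisms of $\mathbb{P}^N$}, Math. Comp. 84 (2015), 289--308.

\bibitem{Kra} A.~Kraus, \textit{Sur l'\'equation $a^3+b^3=c^p$}, Experiment.
Math. 7 (1998), 1--13.

\bibitem{KO} A.~Kraus and J.~Oesterl\'e, \textit{Sur une question de
B.~Mazur}, Math. Ann. 293 (1992), 259--275.

\bibitem{Loo} N.~Looper, \textit{Dynamical uniform boundedness and the
$abc$-conjecture}, Invent. Math. 225 (2021), 1--44.

\bibitem{Moc} D.~Mocanu, \textit{Asymptotic Fermat for signatures $(r,r,p)$
using the modular approach}, Res. Number Theory 9 (2023).

\bibitem{MS94} P.~Morton and J.~H.~Silverman, \textit{Rational periodic points
of rational functions}, Internat. Math. Res. Notices (1994), no.~2, 97--110.

\bibitem{MS95} P.~Morton and J.~H.~Silverman, \textit{Periodic points,
multiplicities, and dynamical units}, J. reine angew. Math. 461 (1995),
81--122.

\bibitem{Nar89} W.~Narkiewicz, \textit{Polynomial cycles in algebraic number
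fields}, Colloq. Math. 58 (1989), 151--155.

\bibitem{Nar13} W.~Narkiewicz, \textit{On a class of monic binomials}, Proc.
Steklov Inst. Math. 280 (2013), suppl.~2, 65--70.

\bibitem{Pan} C.~Panraksa, \textit{Rational periodic points of $x^d+c$ and
Fermat--Catalan equations}, Int. J. Number Theory 18 (2022), 1111--1129.

\bibitem{Pez} T.~Pezda, \textit{Polynomial cycles in certain local domains},
Acta Arith. 66 (1994), 11--22.

\bibitem{Rib} K.~Ribet, \textit{On the equation $a^p+2^\alpha b^p+c^p=0$},
Acta Arith. 79 (1997), 7--16.

\bibitem{Sil} J.~H.~Silverman, \textit{The Arithmetic of Dynamical Systems},
Graduate Texts in Mathematics 241, Springer, 2007.

\bibitem{Wil} A.~Wiles, \textit{Modular elliptic curves and Fermat's Last
Theorem}, Ann. of Math. 141 (1995), 443--551.

\end{thebibliography}
\end{document}
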